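\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\kh}[1]{[\![#1]\!]}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\title{Monodromies of suspension singularities and Khovanov homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the monodromy of $g(x,y)+z^r$ has infinite order in the smooth mapping class group of the Milnor fiber whenever the plane curve singularity $g$ is not topologically weighted homogeneous. This establishes a conjecture of Konno--Lin--Mukherjee--Mu\~noz-Ech\'aniz for these singularities, many of which have monodromy of finite order topologically. We also find an exotic diffeomorphism whose smooth isotopy class forces positive entropy. The proofs use Khovanov homology in place of gauge theory.
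\end{abstract}
\maketitle

\section{Introduction}

A class in $\pi_0\Diff(X,\partial X)$, for a compact $4$-manifold $X$, is \emph{exotic} if it is non-trivial but becomes trivial in $\pi_0\mathrm{Homeo}(X,\partial X)$. Such classes were discovered by Ruberman \cite{Ru}. Singularity theory supplies natural candidates. Let $M$ and $\psi$ be the Milnor fiber and the monodromy of an isolated hypersurface singularity in $\C^3$. If $\partial M$ is a rational homology sphere, then any power of $\psi$ that acts trivially on $H_2(M)$ is topologically trivial, by Orson--Powell \cite{OP}.

For a weighted homogeneous singularity, a power of $\psi$ is the boundary Dehn twist. Konno--Mallick--Taniguchi \cite{KMT} showed that this twist is exotic for the Brieskorn fibers $M(2,3,7)$ and $M(2,3,11)$, and Miyazawa \cite{Miy} did so for infinitely many $M(2,q,r)$. The spin number of \cite{KLMM3}, computed by You--Zhang \cite{YZ} and Mu\~noz-Ech\'aniz \cite{ME}, detects many more powers of monodromies. When $b^+(M)>2$, it takes values in $\mathbb{Z}/2$, like Miyazawa's invariant, so it cannot show that an order is infinite.

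Konno--Lin--Mukherjee--Mu\~noz-Ech\'aniz proved that $\psi$ has infinite order for weighted homogeneous singularities of geometric genus one \cite{KLMM1}. In \cite{KLMM2} they state the same result for all weighted homogeneous singularities other than the ADE ones, and for small $\mu$-constant deformations of these.\footnote{That argument uses the homotopy coherent actions of \cite{KPT}. We have not been able to verify their construction over simplices of dimension at least four. Nothing in this paper depends on it.} They conjecture there that $\psi$ has infinite order in $\pi_0\Diff(M,\partial M)$ for \emph{every} non-ADE singularity. Without weights there is no circle action on the link, so the methods of these papers do not apply.

We prove the conjecture for all suspensions of plane curves that are not of weighted homogeneous type. Recall that every double point is a suspension $g(x,y)+z^2$.

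\begin{theorem}\label{mono}
Let $g\colon(\C^2,0)\to(\C,0)$ have an isolated critical point and let $r\ge2$. Suppose that $g$ is not topologically equivalent to a weighted homogeneous polynomial. Then the monodromy $\psi$ of $g(x,y)+z^r$ has infinite order in $\pi_0\Diff(M)$, and hence in $\pi_0\Diff(M,\partial M)$.
\end{theorem}

The isotopies here may move the boundary, which is more than the conjecture asks. In this form the hypothesis cannot be dropped, since a weighted homogeneous monodromy is freely isotopic to a periodic map.

\begin{corollary}\label{exotic}
Let $g$ be irreducible with at least two Puiseux pairs, and let $r$ be a prime power. Then $\psi$ has finite order in $\pi_0\mathrm{Homeo}(M,\partial M)$ and infinite order in $\pi_0\Diff(M)$.
\end{corollary}

An example is $z^2+(y^2-x^3)^2-4x^5y-x^7$, and the geometric genus can be arbitrarily large. The corollary is a four-dimensional counterpart of A'Campo's discovery \cite{AC} that the monodromy of a plane curve can have infinite order geometrically and finite order homologically.

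Our method also has a dynamical consequence.

\begin{theorem}\label{entropy}
There are a compact simply connected $4$-manifold $X$, an exotic class in $\pi_0\Diff(X,\partial X)$, and a constant $\lambda>0$ with the following property. Every $C^\infty$ representative of the class that fixes a neighborhood of $\partial X$ has topological entropy at least $\lambda$.
\end{theorem}

These results follow from a theorem on isotopies of spheres. Let $\Sigma$ be a compact orientable surface without closed components, possibly disconnected, and put $W=\Sigma\times[0,1]$. Embed $W$ in the boundaries of two oriented $4$-balls $B_1,B_2$ so that the gluing
\[
X=B_1\cup_W B_2
\]
is oriented. We identify $\Sigma$ with $\Sigma\times\{1/2\}$.

\begin{theorem}\label{main}
Assume that $\Sigma$ is quasipositive in both $\partial B_1$ and $\partial B_2$. Let $c\subset\Sigma$ be a simple closed curve that has surface framing $-1$ in both spheres and bounds smooth disks $\Delta_j\subset B_j$. Let $S'\subset\operatorname{int}X$ be smoothly isotopic to $S=\Delta_1\cup\Delta_2$.
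\begin{enumerate}
\item If $S'$ meets $W$ transversely in a simple closed curve $c'\subset\Sigma$, then $c'$ is isotopic to $c$ in $\Sigma$.
\item If $\ell\subset\Sigma$ is a properly embedded arc and $S'$ is transverse to the disk $\ell\times[0,1]$, then $S'$ meets this disk in at least $i(\ell,c)$ points, where $i$ is the geometric intersection number.
\end{enumerate}
\end{theorem}

To prove this, we cut a surface along $W$ and obtain a class and a functional on the Khovanov homologies of two links. We pair them through a natural transformation that only sees the curve $c$. The transformation exists because Ng's bound \cite{Ng} places the two homologies on opposite sides of one diagonal.

The invariant is in the spirit of skein lasagna modules \cite{MWW}. Ren--Willis \cite{RW} used those modules to detect exotic $4$-manifolds, and they are applied to exotic diffeomorphisms in \cite{Hom}. Grading by curves goes back to Asaeda--Przytycki--Sikora \cite{APS}. Our dg category is a twisted version of that of Hogancamp--Rose--Wedrich \cite{HRW}, built with the derived traces of \cite{GHW}. We obtain coherence from the vanishing of negative Ext groups, as in \cite{LMRSW}, and we fix signs by Lee's deformation, as in \cite{Sa}.

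We do not prove the whole conjecture. Our argument says nothing about the weighted homogeneous case, or about singularities that are not suspensions.

\section{Review of Khovanov homology}

\subsection{Tangles and cobordisms}
We use Bar-Natan's theory \cite{BN} over $\C$, with Frobenius algebra $V=\C[x]/(x^2)$. A dotted cobordism between crossingless tangles with $2m$ endpoints has degree
\[
\delta=\chi-m-2\cdot\#\{\text{dots}\}.
\]
If two such tangles close up to $k$ circles, the space of morphisms between them is $V^{\otimes k}$. Its top degree is $k-m$, and the top part is spanned by the union of undotted disks.

For a diagram $D$, let $\kh D$ be the cube of resolutions, \emph{with no shift in $\delta$}. All complexes are bigraded by the homological degree $h$, which governs signs, and by $\delta$. Differentials have bidegree $(1,-1)$. For a link diagram of writhe $w$, the group $Kh^{h,q}$ sits in degree $\delta=q-h-w$. We need four facts.

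\begin{itemize}
\item[(K1)] An oriented tangle cobordism induces a homogeneous chain map. Up to homotopy and sign, this map depends only on the isotopy class of the cobordism rel boundary. The second and third Reidemeister moves preserve $\delta$. All this also holds for the deformation $x^2=t$ \cite{BN}.

In particular, stacking with a braid diagram, possibly with curls, is invertible up to homotopy. So if $T$ is such a diagram stacked with a crossingless matching, every homogeneous self-equivalence of $\kh T$ is homotopic to a scalar.

\item[(K2)] If a link has a Legendrian representative with Thurston--Bennequin number $tb$, then $Kh^{h,q}=0$ for $q-h<tb$ \cite{Ng}.

\item[(K3)] Every torus in $\mathbb{R}^4$ induces multiplication by $\pm2$ \cite{Ta}. Double a slice disk for a knot $J$ and add a trivial handle. This shows that the maps $\C\to Kh^{0,1}(J)$ and $Kh^{0,-1}(J)\to\C$ induced by the disk are non-zero.

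\item[(K4)] At $t=1$, the idempotents $(1\pm x)/2$ color arcs by $\pm$. The summand of $\kh D$ given by a coloring of the edges of $D$ is contractible unless each strand changes color at each crossing. In that case it is equivalent to a single colored resolution \cite{BM}.
\end{itemize}

At $t=1$, the morphisms between two colored crossingless tangles with the same boundary colors form a line. Take any abstract cobordism $C_+\sqcup C_-$ between them, where $C_\pm$ has color $\pm$. A tube or a handle of color $\pm$ multiplies a cobordism by $\pm2$. Hence
\begin{equation}\label{can}
\sqrt2^{\,\delta(C_+)}\,\sqrt{-2}^{\,\delta(C_-)}\;C_+\sqcup C_-
\end{equation}
does not depend on the cobordism. We call it the \emph{canonical isomorphism}. Canonical isomorphisms are closed under composition and stacking.

\subsection{Quasipositive surfaces}
We call a surface in $S^3$ quasipositive if it is so in the sense of Rudolph for some orientation. Milnor fibers of plane curves and plumbings of positive Hopf bands are quasipositive, and so is every $\pi_1$-injective subsurface of a quasipositive surface \cite{Rud}. By Baader--Ishikawa \cite{BI}, the quasipositive surfaces are exactly the ribbons of Legendrian graphs, up to isotopy. It follows that split unions of quasipositive surfaces are quasipositive. Using Reeb push-offs, so are unions of parallel copies of one such surface.

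\begin{lemma}\label{bound}
Let $\gamma$ be a multicurve on a quasipositive surface, with no component bounding a disk in the surface. Let $D$ be a planar diagram of $\gamma$ whose blackboard framing is the surface framing. Then the homology of $\kh D$ lies in $\delta\ge0$, and that of the mirror diagram lies in $\delta\le0$.
\end{lemma}

\begin{proof}
An annular neighborhood of $\gamma$ is quasipositive, so it is a Legendrian ribbon. Thus $\gamma$ has a Legendrian representative whose $tb$ is the writhe of $D$. Apply (K2). Mirroring negates $\delta$.
\end{proof}

\section{Definition of the invariant and calculations}

\subsection{Plats and signs}
Orient $\Sigma$ and write $\Sigma=\Sigma_-\cup\Sigma_+$, where $\Sigma_-$ is a disjoint union of disks and $\Sigma_+$ is a disjoint union of bands attached to them. We call the attaching arcs \emph{gates}. A \emph{diagram on $\Sigma$} is a link diagram that runs through each band as a set of parallel strands. It has $n_a$ points on the gate $a$. The vector $n=(n_a)$ modulo $2$ records the mod $2$ homology class of the link in $W$. We fix this class. All vectors $n$ below have the corresponding parity.

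Draw $\Sigma_+$ in an upper half-plane and $\Sigma_-$ in a lower half-plane, preserving orientations, with the gates on the boundary lines. Join corresponding gates by a braid $\beta$ of ribbons that lie flat in the plane and may have curls. We call the resulting embedding of $W$ in $S^3$ a \emph{plat}.

Let $\iota_1,\iota_2\colon W\to S^3$ be orientation-preserving embeddings. We may assume that both are plats on the same drawings. Indeed, put the disks in place, insert a new disk at each local minimum of a band, and pull the new disks down. Each band then has a single maximum, so we have a plat. Further subdivision preserves this property, and changing the drawings only changes the braid.

A \emph{word} is a vertical sequence of cups, caps and crossings, each placed at one gate. It is \emph{flat} if it has no crossings. The words with $n'$ points on top and $n$ points at the bottom form a dg category $\cP(n',n)$. Its morphism complexes are the tensor products, over the gates, of Bar-Natan's morphism complexes. Concatenation makes $\cP$ a strict dg $2$-category. We write it by juxtaposition, from top to bottom.

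For a plat with braid $\beta$, let $\beta_n$ be the cable of $\beta$ with $n_a$ strands on the ribbon $a$. Let $\epsilon_a\in\{0,1\}$ be the parity of the number of crossings met along one of these strands. It depends only on the drawings and on the parity of $n$, so it is the same for $\iota_1$ and $\iota_2$. For a morphism $e=\bigotimes_a e_a$ of flat words, put
\[
\alpha(e)=\sqrt{-1}^{\,\sum_a\epsilon_a\delta(e_a)}\,e .
\]
This respects composition and concatenation.

\begin{lemma}\label{signs}
After shifting each $\kh{\beta_n}$ in the homological degree, there are homotopy equivalences $u_E\colon\beta_{n'}E\to E\beta_n$ of bidegree $(0,0)$, for flat words $E$, such that
\[
u_{EF}=(Eu_F)\circ(u_EF),\qquad u_{E'}\circ(\beta_{n'}e)\simeq(\alpha(e)\beta_n)\circ u_E
\]
for every morphism $e\colon E\to E'$.
\end{lemma}

\begin{proof}
We work with $x^2=t$ and set $t=0$ at the end. At $t=1$, color the bottom endpoints of $\beta_n$ by $+$. The top endpoints on the ribbon $a$ must then have color $(-1)^{\epsilon_a}$. By (K4), this summand is equivalent to one colored crossingless tangle $b_n$. Fix such an equivalence, and shift $\kh{\beta_n}$ so that $b_n$ has $h=0$.

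If $E$ is a single cup or cap, sliding it along its ribbon gives an equivalence $u_E$ that preserves $\delta$. On the colored summands it is an isomorphism $b_{n'}E\to Eb_n$, so it also preserves $h$. Rescale $u_E$ so that this isomorphism is canonical. Define $u_E$ for longer words by the first formula. It is again canonical on the summands where $E$ has color $+$ below $\beta$ and colors $(-1)^{\epsilon_a}$ above $\beta$.

A dot is half a handle, so it suffices to prove the second formula when $e$ is an undotted cobordism without closed components. Give $e$ a checkerboard orientation. The maps $u_{E'}\circ(\beta_{n'}e)$ and $(e\beta_n)\circ u_E$ are non-zero multiples of maps induced by isotopic cobordisms. By (K1), the first is homotopic to a non-zero constant times the second. We read off the constant on the colored summands. By \eqref{can}, the two maps are the canonical isomorphism multiplied by $\sqrt2^{\,-\delta(e)}$ and by $\sqrt2^{\,-\delta(e)}\sqrt{-1}^{\,-\sum\epsilon_a\delta(e_a)}$, respectively. This gives the formula.
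\end{proof}

\subsection{The category of the surface and its Khovanov modules}
Let $\cL(n)$ be the dg category of tangle diagrams in $\Sigma_-$ with boundary $n$. We treat stacked objects as formal concatenations, so that $\cP$ acts strictly on $\cL$ from the left.

Let $I_m$ denote parallel strands in the bands, with boundary $m$. Let $\cU^\flat(n)$ have as objects the concatenations $I_mE$, where $E$ is a flat word from $m$ to $n$, and as morphisms the Bar-Natan cobordisms in $\Sigma_+$. Flat words act on the right by stacking, where a morphism $e$ acts as $\alpha(e)$.

For the plat $\iota_j$, with braid $\beta$, form another dg category with the same objects. Use the morphism complexes between the planar diagrams $I_m\beta_mE$, and let flat words act by ordinary stacking. By Lemma \ref{signs} and the invertibility of $\beta_n$, its homology is concentrated in $h=0$ and is isomorphic to $\cU^\flat(n)$, compatibly with the actions.

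Let $\cU^\flat_j(n)$ be the subcategory of this dg category spanned by the morphisms with $h<0$ and the cycles with $h=0$. It is preserved by the action. Passing to homology gives a dg functor $\cU_j^\flat\to\cU^\flat$ that commutes strictly with the actions and is a quasi-isomorphism on morphisms.

Now allow $E$ to have crossings, and regard $I_mE$ as the twisted complex given by its cube of resolutions. We obtain dg categories $\cU_j(n)$ and $\cU(n)$ with right actions of $\cP$, and a quasi-isomorphism $\cU_j\to\cU$ commuting with the actions.

\begin{definition}
The objects of $\cC$ are the pairs $(U,L)$ with $U\in\cU(n)$ and $L\in\cL(n)$ for some $n$. The complex of morphisms from $(U,L)$ to $(U',L')$ is the bar complex
\begin{equation}\label{bar}
\bigoplus_{p\ge0}\ \bigoplus_{E_0,\dots,E_p}\cU(U,U'E_0)\otimes\cP(E_0,E_1)\otimes\dots\otimes\cP(E_{p-1},E_p)\otimes\cL(E_pL,L'),
\end{equation}
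where the $E_k$ lie in $\cP(n',n)$ and the $p$-th term is shifted by $(-p,p)$. Define $\cC_j$ in the same way from $\cU_j$.
\end{definition}

The terms of \eqref{bar} form a simplicial object. Two $p$-simplices are composed by concatenating their words and composing their outer factors. The Eilenberg--Zilber shuffle map turns this into an associative composition on \eqref{bar}. The induced functor $\cC_j\to\cC$ is the identity on objects and a quasi-isomorphism on morphisms. A diagram on $\Sigma$ gives an object $(I_n,L)$.

By a module we mean a dg functor to bigraded complexes. Send $(I_mE,L)$ to the complex of the planar link diagram $I_m\beta_mEL$. Let a $0$-simplex act by the composite of its two factors, and let higher simplices act by zero. This defines a $\cC_j$-module. Through the equivalence of derived categories \cite{Ke}, it gives a $\cC$-module $K_j$. For a diagram $D$ on $\Sigma$, the homology $HK_j(D)$ is the Khovanov homology of $\iota_j(D)$.

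Call a diagram on $\Sigma$ \emph{normal} if it has no crossings, no component inside a disk, and no arc in $\Sigma_-$ with both ends on one gate. A normal multicurve has no null-homotopic component. Every multicurve without such components has a normal form, unique up to isotopies that preserve the gates.

\begin{lemma}\label{moves}
\begin{enumerate}
\item Let $C\subset W\times[0,1]$ be an oriented cobordism between links with diagrams $D$ and $D'$. There is a class in $H\cC(D,D')$ that acts on $HK_j$ as a non-zero multiple of the map induced by $\iota_j(C)$, for both $j=1,2$.
\item Every object of $\cC$ is equivalent to a diagram. In the derived category, a diagram is built by shifts and cones from the normal forms of its resolutions, with null-homotopic circles deleted.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t_E\colon(UE,L)\to(U,EL)$ be the $0$-simplex given by $E$ and two identity maps. It acts on $HK_j$ as the identity, and we claim that it is invertible in $H\cC$.

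Cups, caps and crossings have adjoints up to homotopy. So there are cycles $\eta\colon1\to EE^*$ and $\varepsilon\colon E^*E\to1$ that satisfy the zigzag identities in homology. The $0$-simplex $(U\eta)\otimes(\varepsilon L)$ at $E^*$ is a morphism in the opposite direction. In either composite with $t_E$, a $1$-simplex moves $\eta$ or $\varepsilon$ to the other tensor factor, and a zigzag identity then gives the identity. This proves the claim.

(1) Up to isotopy, $C$ is a composite of elementary cobordisms in $\Sigma_-$ and of slides of a cup, cap or crossing along a band. The former are morphisms of $\cL$ and act as required.

A slide replaces $(I_n,EL)$ by $(I_{n'},E'L)$, where $E'$ is $E$ moved to the other gate of the band. Choose a homogeneous homotopy equivalence $w\colon I_nE\to I_{n'}E'$ in $\cU$, and take the class $t_{E'}\,w\,t_E^{-1}$. The lift of $w$ to $H\cU_j$ gives a homotopy equivalence $I_n\beta_nE\to I_{n'}\beta_{n'}E'$. By (K1), it is a non-zero multiple of the map induced by the slide.

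(2) The maps $t_E$ prove the first assertion. A crossing is a cone, and a circle inside a disk can be delooped. An innermost arc with both ends on one gate can be slid through the adjacent band, which lowers $\sum n_a$. Repeating these steps gives the second assertion.
\end{proof}

Let $\cC_0\subset\cC$ be the full subcategory of normal multicurves. By part (2), $\cC_0$ and $\cC$ have equivalent derived categories.

\subsection{Calculation of the top degree}

\begin{proposition}\label{top}
The category $H\cC_0$ lies in degrees $\delta\le0$. Its part $\cA$ of degree $\delta=0$ has $h=0$ and is semisimple. For a simple closed curve $c$, we have $\cA(c,c)=\C$, and $\cA(c,\gamma)=0$ unless $\gamma$ has a component isotopic to $c$.
\end{proposition}

\begin{proof}
Let $\gamma,\gamma'$ be normal, with vectors $n,n'$. Every word is built by shifts and cones from crossingless matchings. By Morita invariance, we may therefore replace \eqref{bar} by the normalized bar complex in which the $E_k$ are crossingless matchings and the middle factors have $\delta\le-1$. A middle factor of degree $-1$ is a multiple of the saddle between two \emph{adjacent} matchings, that is, matchings that differ in exactly two arcs.

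Let $Z$ be the disjoint union of the sets of points of $\gamma$ and of $\gamma'$ on the gates. A matching $E$ is an involution of $Z$ that preserves gates. The arcs in $\Sigma_\pm$ give involutions $\sigma_\pm$ of $Z$, which move every point to a different gate by normality. So $E$ and $\sigma_\pm$ close up to at most $|Z|/4$ circles, with equality exactly when they commute.

The two outer factors of \eqref{bar} therefore have total degree at most
\[
\Bigl(\frac{|Z|}4-\frac{\sum n_a}2\Bigr)+\Bigl(\frac{|Z|}4-\frac{\sum n'_a}2\Bigr)=0 .
\]
The middle factors cancel the shift by $p$, so the whole complex lies in $\delta\le0$. Its part of degree $0$ has a basis consisting of the paths $(E_0,\dots,E_p)$ of successively adjacent matchings in which $E_0$ commutes with $\sigma_+$ and $E_p$ commutes with $\sigma_-$. There are no boundaries in this degree.

We show that there are no non-zero cycles with $p\ge1$. Suppose that $z$ is one. Its $p+1$ faces lie in different summands, according to which factor has lost a degree, so each face vanishes. A product of two saddles is non-zero, and so is the product of a saddle with a top generator of an outer factor. We conclude:

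\begin{itemize}
\item[$(*)$] Fix a path in the support of $z$ and a position $k$. Consider the paths in the support that agree with it away from position $k$. Their products at position $k$ are linearly dependent. In particular, there are at least two such paths.
\end{itemize}

\emph{Step 1: a partition.} Say that a matching \emph{respects} a partition of $Z$ if matched points lie in the same block. We claim that if every $E_0$ in the support respects a partition, then so does every $E_k$.

Suppose that every $E_k$ respects it but some $E_{k+1}$ does not. Then exactly two arcs of $E_{k+1}$ join different blocks, and $E_{k+1}$ has only one neighbor that respects the partition. This contradicts $(*)$ at position $k$, and the claim follows. The same argument works starting from $E_p$.

Let $\Pi$ be the finest partition respected by all matchings in the support. Each block lies in one gate. Every $E_0$ commutes with $\sigma_+$, so it respects $\sigma_+\Pi$. By the claim, $\sigma_+\Pi=\Pi$. Likewise $\sigma_-\Pi=\Pi$.

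\emph{Step 2: a height function.} The involutions $\sigma_\pm$ arrange the blocks in cycles. In each cycle, orient the gate at one block and transport this orientation along the parallel strands. This is consistent because $\Sigma$ is orientable. Order each block by listing its points of $\gamma$ forwards and then its points of $\gamma'$ backwards. The maps $\sigma_\pm$ preserve these orders, and the matchings are non-crossing for them.

For $E$ respecting $\Pi$, let $\operatorname{ht}(E)$ be the sum, over its arcs, of the distance between the two ends in these orders. Two adjacent matchings that respect $\Pi$ differ on four points $v_1<v_2<v_3<v_4$ of one block. The higher one has the nested arcs $v_1v_4$, $v_2v_3$, and the lower one has $v_1v_2$, $v_3v_4$.

Choose a path in the support that maximizes $\sum_k\operatorname{ht}(E_k)$, and a position $k$ where $\operatorname{ht}(E_k)$ is least along this path. By maximality, in each of the paths in $(*)$ the $k$-th matching is lower than its neighbors. We reach a contradiction in each of three cases.

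\emph{Case $0<k<p$ and $E_{k-1}=E_{k+1}=E$.} A lower neighbor of $E$ is determined by the inner arc $v_2v_3$, since $v_1v_4$ must be the innermost arc of the block that surrounds it. The product of the two saddles is the sum of the dots on these two arcs. These pairs of arcs are the edges of a forest, so the products are linearly independent.

\emph{Case $0<k<p$ and $E=E_{k-1}\ne E_{k+1}=E'$.} We show that $E$ and $E'$ have at most one common lower neighbor $F$. (The argument is modelled on the oriented circle diagrams of \cite{BS}.) Let $v_i$ and $v_i'$ be the points at which $F$ differs from $E$ and from $E'$. Let $O$ be the set of left ends of the arcs of $F$. It determines $F$.

Each arc of $E$ or $E'$ has exactly one end in $O$. This is its left end, except for $v_2v_3$ in $E$ and $v_2'v_3'$ in $E'$. It is therefore enough to show that $O$ contains the leftmost point $v$ of each circle of $E\cup E'$. If $v\notin O$, then $v=v_2=v_2'$, and so $v_1=v_1'$. Since $E\ne E'$, the arc $v_3v_4$ belongs to $E'$. The circle through $v_2$ then passes through $v_3$, $v_4$ and $v_1$. This is impossible, as $v_1<v_2$.

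\emph{Case $k=0$; the case $k=p$ is symmetric.} Let $Q$ be the set of four points on which $E_0$ and $E_1$ differ. Then $E_1$ is nested on $Q$. It is not nested on $\sigma_+Q$, because it agrees there with $E_0$, which commutes with $\sigma_+$. The matchings $E_1$ and $\sigma_+E_1\sigma_+$ differ exactly on $Q\cup\sigma_+Q$. So any other neighbor of $E_1$ that commutes with $\sigma_+$ is obtained by changing $E_1$ on $\sigma_+Q$, and it is higher than $E_1$.

Each case contradicts $(*)$, so there is no such $z$.

\emph{Step 3: the category $\cA$.} We have shown that $\cA(\gamma,\gamma')$ has a basis consisting of the matchings $E$ that commute with both $\sigma_\pm$. For such a matching, the disks in $\Sigma_\pm\times[0,1]$ glue to disjoint annuli joining isotopic components. So $E$ amounts to a Temperley--Lieb diagram for each isotopy class $b$ of curves, between the copies of $b$ in $\gamma$ and those in $\gamma'$. Composition stacks these diagrams.

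A closed loop in the class $b$ gives a torus, which we evaluate by delooping at every gate that $b$ crosses. The two terms contribute $\nu+\nu^{-1}$, where $\nu$ is a product of factors $\sqrt{-1}^{\,\pm\epsilon_a}$, one for each passage of $b$ through a gate $a$. The sum of these $\epsilon_a$ is even, since a component of a planar link diagram meets an even number of crossings, counted with multiplicity. Hence the loop value is $\pm2$.

Thus $\cA$ is a full subcategory of a tensor product of Temperley--Lieb categories with loop values $\pm2$. These are semisimple over $\C$. The assertions about $c$ can be read off from the basis.
\end{proof}

\subsection{The natural transformation}
Call a $\cC$-module \emph{non-positive} or \emph{non-negative} if its homology on normal multicurves lies in $\delta\le0$ or in $\delta\ge0$, respectively. Write $H_\delta$ for this homology in degree $\delta$. It is an $\cA$-module. Maps of modules are taken in the derived category and preserve $\delta$; we allow shifts in $h$. The next lemma is a standard truncation argument, compare \cite{KN}.

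\begin{lemma}\label{trunc}
For every non-positive module $P$ there is a map $P\to\widehat P$ such that:
\begin{itemize}
\item $H_0P\cong H_0\widehat P$, and $H_\delta\widehat P=0$ for $\delta\neq0$;
\item every map from $P$ to a non-negative module factors through $\widehat P$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\cA$ is semisimple, $H_{<0}P$ is a direct sum of shifted summands of representable $\cA$-modules. Let $Q$ be the corresponding sum of shifted summands of representable $\cC$-modules, with its map $Q\to P$. By Proposition \ref{top}, $Q$ has homology in $\delta\le-1$, and $H_{-1}Q\cong H_{-1}P$.

The connecting map of a cone lowers $\delta$ by one. So the cone $P_1$ of $Q\to P$ is non-positive, $H_0P\cong H_0P_1$, and the map $H_{<0}P\to H_{<0}P_1$ is zero. Every map from $Q$ to a non-negative module vanishes, so every map from $P$ to such a module extends over $P_1$. Iterate, and let $\widehat P$ be the homotopy colimit.
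\end{proof}

\begin{proposition}\label{pi}
Suppose that $K_1$ is non-positive and $K_2$ is non-negative. Let $c$ be a normal simple closed curve, and let $\xi_j\in H_0K_j(c)$ be non-zero homogeneous classes. Then there is a map $\pi\colon K_1\to K_2$ with $\pi(\xi_1)=\xi_2$ that vanishes on $HK_1(D)$ unless some resolution of $D$ has a component isotopic to $c$.
\end{proposition}

\begin{proof}
Put $P=\cC(c,-)$. The class $\xi_2$ gives a map $P\to K_2$, which factors through $\widehat P$.

The $\cA$-module $H_0P=\cA(c,-)$ is simple, so $\xi_1$ identifies it with a summand of $H_0K_1$. Choose a sum $P'$ of summands of representable modules, and a map $P'\to K_1$ that identifies $H_0P'$ with a complement. By Lemma \ref{trunc}, we get a map $\widehat P\oplus\widehat{P'}\to\widehat{K_1}$, and it is a quasi-isomorphism. Let $\pi$ be the composite
\[
K_1\to\widehat{K_1}\simeq\widehat P\oplus\widehat{P'}\to\widehat P\to K_2 .
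\]
It sends $\xi_1$ to $\xi_2$. By Proposition \ref{top} and Lemma \ref{moves}(2), $\widehat P(D)$ is acyclic if no resolution of $D$ has a component isotopic to $c$.
\end{proof}

\section{Exotic diffeomorphisms}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Identify $\partial B_1$ with $S^3$ by an orientation-reversing map, and $\partial B_2$ with $S^3$ by an orientation-preserving map. The resulting embeddings $\iota_1,\iota_2$ induce the same orientation on $W$, and we orient $\Sigma$ accordingly. Carry out Section 3 for the mod $2$ class of $c$. By Lemma \ref{bound}, $K_1$ is non-positive and $K_2$ is non-negative.

The curve $c$ has non-zero framing, so it is not null-homotopic, and we may assume that it is normal. The diagrams $\iota_1(c)$ and $\iota_2(c)$ have writhes $+1$ and $-1$. By (K3), $\Delta_1$ gives a non-zero class $\xi_1\in H_0K_1(c)$, and $\Delta_2$ gives a functional that is non-zero on some homogeneous $\xi_2\in H_0K_2(c)$. Let $\pi$ be given by Proposition \ref{pi}.

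Insert a collar, so that $X=B_1\cup(W\times[-1,1])\cup B_2$. Let $F\subset\operatorname{int}X$ be a closed oriented surface homologous to $S$. For generic $s\in(-1,1)$, it meets $W\times\{s\}$ in a link, which a further isotopy in $W$ presents by a diagram $D$ on $\Sigma$. The two halves of $F$ lie in $4$-balls. They give a class $\xi_F\in HK_1(D)$ and a functional $\eta_F$ on $HK_2(D)$. Define
\[
\Theta(F)=\eta_F(\pi(\xi_F))\in\C,
\]
up to multiplication by a non-zero number.

Changing $s$ or $D$ transfers a cobordism in $W\times[0,1]$ from one half of $F$ to the other. By Lemma \ref{moves}(1) and the naturality of $\pi$, this does not change $\Theta(F)$.

Next, $\Theta(F)$ is an isotopy invariant. By isotopy extension and fragmentation, it suffices to consider an isotopy supported on the $B_1$ side of $s=1/2$ or on the $B_2$ side of $s=-1/2$. Cut at a level that misses the support. Then one half of $F$ is unchanged, and the other changes by an isotopy rel boundary. The complement of a boundary point in a $4$-ball is a half-space, so (K1) applies and proves invariance.

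By construction $\Theta(S)\ne0$, and hence $\Theta(S')\neq0$. By Proposition \ref{pi}, \emph{every diagram of $S'\cap W$ has a resolution with a component isotopic to $c$}. This gives (1).

For (2), perturb $S'$ so that $S'\cap W$ has a generic projection to $\Sigma$. This projection meets $\ell$ once for each point of $S'\cap(\ell\times[0,1])$, and so does each of its resolutions. One of these resolutions contains a curve isotopic to $c$, which gives the bound.
\end{proof}

\subsection{Examples}

\begin{proof}[Proof of Theorem \ref{mono}]
Let $g\colon B\to D$ be a Milnor representative of $g$ over a small round disk $D$. Thus $B$ is a $4$-ball, and the fibers over $\partial D$ are the pages of an open book on $\partial B$. For small $\epsilon\neq0$, the Milnor fibration of $g+z^r$ is given by the manifolds
\[
M_\epsilon=\{(p,z)\in B\times\C\mid g(p)=\epsilon-z^r\};
\]
see \cite{KaN}. Fix $\epsilon>0$. Put $M=M_\epsilon$ and $\Sigma_g=g^{-1}(\epsilon)$, and let $\varphi$ be the monodromy of $g$ on $\Sigma_g$.

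\emph{The decomposition.} The function $z$ fibers $M$ over a disk, with singular fibers over the $r$-th roots $z_1,\dots,z_r$ of $\epsilon$. Cut this disk by $r-1$ disjoint arcs into a row of $r$ disks, the $k$-th containing $z_k$. Let $\kappa$ be the union of the segments from $0$ to $z_1$ and to $z_2$. We arrange that the first arc meets $\kappa$ exactly at $0$ and that the other arcs miss $\kappa$.

This writes $M$ as a chain of $r$ copies of $B$, glued along thickened pages. Attach $1$-handles away from the cuts, joining the odd copies into one ball $B_1$ and the even copies into one ball $B_2$. We obtain $M\subset X=B_1\cup_WB_2$, where $\Sigma$ consists of $r-1$ copies of $\Sigma_g$. In each $\partial B_j$ this surface is a split union of pages and pairs of parallel pages, so it is quasipositive.

Let $c\subset\Sigma_g$ be a vanishing cycle of a Morsification of $g$. It has framing $-1$ and bounds a thimble in $B$. We may take the thimble to lie over the union of a small disk $D'$ about $0$ and the segment $[0,\epsilon]$. Its lifts to the sheets of $z_1$ and $z_2$ form a sphere $S_c\subset M$ as in Theorem \ref{main}.

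\emph{The monodromy.} Choose a flow $h_\theta$ on $B$ such that $g\circ h_\theta=e^{\sqrt{-1}\theta}g$ outside $g^{-1}(D')$. It lifts to a family of diffeomorphisms
\[
M_\epsilon\to M_{e^{\sqrt{-1}\theta}\epsilon},\qquad(p,z)\mapsto(h_\theta(p),z'),
\]
where $z'=e^{\sqrt{-1}\theta/r}z$ outside small disks about the $z_k$. For $\theta=2\pi r$ we get a representative $\Psi$ of $\psi^r$ in $\pi_0\Diff(M)$. It preserves the function $z$ outside these small disks, and it acts on the fiber over $z=0$ as $\varphi^r$. Therefore $\Psi^m(S_c)$ meets $W$ exactly in the curve $\varphi^{rm}(c)$.

Suppose that $\psi^m$ is trivial in $\pi_0\Diff(M)$ for some $m>0$. Then $\Psi^m(S_c)$ is isotopic to $S_c$ in $X$. By Theorem \ref{main}(1), $\varphi^{rm}$ fixes the isotopy class of every vanishing cycle.

The hypothesis on $g$ implies that $\mu(g)\ge2$. A distinguished system of vanishing cycles is a basis of $H_1(\Sigma_g)$ with connected intersection graph \cite{AGV}. Such a system fills $\Sigma_g$. Otherwise it would lie in one component of the complement of an essential non-peripheral curve, and such a component does not carry all of $H_1(\Sigma_g)$.

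A mapping class that fixes each curve of a filling system is freely isotopic to a periodic map \cite{FM}. So $\varphi$ is freely isotopic to a periodic map, and the exterior of the link of $g$ is Seifert fibered. The algebraic links with this property are the links of weighted homogeneous polynomials \cite{EN}. This contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary \ref{exotic}]
The link of $g$ is a knot that is not a torus knot, so Theorem \ref{mono} applies. The boundary of $M$ is a cyclic branched cover of this knot of prime power order, so it is a rational homology sphere.

The homological monodromy of an irreducible plane curve has finite order \cite{Le}. By the Sebastiani--Thom theorem \cite{AGV}, so does that of $g+z^r$. Since $M$ is simply connected, \cite{OP} shows that a power of $\psi$ is topologically trivial relative to the boundary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{entropy}]
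Misev \cite{Mis} constructs fibered knots with the Seifert form of the torus knot $T(2,5)$, whose fibers are plumbings of positive Hopf bands and whose monodromies have stretch factor greater than $1$. Let $\Sigma$ and $\varphi$ be the fiber and the monodromy of one of them.

The map $\varphi$ is a product of Dehn twists along the cores of the bands. So some core $c$ meets a pseudo-Anosov piece of $\varphi$ essentially. For a suitable arc $\ell$, we then have
\[
\lambda:=\limsup_{k\to\infty}\frac1k\log i(\ell,\varphi^{10k}(c))>0 .
\]
The curve $c$ is an unknot with framing $-1$.

Glue two copies of $B^4$ along a thickened page $W$ to form $X$. This manifold is simply connected, and $H_2(X)\cong H_1(\Sigma)$. Its boundary is the double branched cover of the knot, so it is a rational homology sphere. The return map of the open book is isotopic to the identity of $S^3$, so it extends over $B^4$. Two copies of the extension glue to a diffeomorphism $\Psi$ of $X$ that restricts to $\varphi\times\mathrm{id}$ on $W$.

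On $\partial X$, the map $\Psi^2$ is the return map of the lifted open book. So $\Psi^{10}$ is isotopic to a diffeomorphism $\Phi$ that fixes a neighborhood of $\partial X$. The homological monodromy of $T(2,5)$ has order $10$. Hence $\Phi$ acts trivially on $H_2(X)$, and it is topologically trivial by \cite{OP}.

Let $G$ be smoothly isotopic to $\Phi$ and fix a neighborhood of $\partial X$. Let $S$ be a sphere for $c$ as in Theorem \ref{main}. Then $G^k(S)$ is isotopic to $\Psi^{10k}(S)$, which is such a sphere for the curve $\varphi^{10k}(c)$.

A neighborhood of $\ell\times[0,1]$ is a product $D^2\times D^2$ of parallel disks. By Sard's theorem and Theorem \ref{main}(2), almost every one of them meets $G^k(S)$ in at least $i(\ell,\varphi^{10k}(c))$ points. By the area formula, the area of $G^k(S)$ is at least a fixed positive multiple of this number.

Yomdin's theorem \cite{Yo} says that the entropy of a $C^\infty$ map of a closed manifold is at least the exponential growth rate of the volumes of the images of any compact submanifold. Apply it to $G$, extended by the identity to the double of $X$. The entropy of $G$ is then at least $\lambda$. In particular, $\Phi$ is not smoothly isotopic to the identity, so it is exotic.
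\end{proof}

\end{document}
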